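\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{restate}[1]{\medskip\noindent{\bf #1.}\itshape}{\par\medskip}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bN}{\boldsymbol{N}}
\newcommand{\bPi}{\boldsymbol{\Pi}}

\begin{document}

\title{A depth rigidity theorem for read-once formulas}
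\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the balancing theorem of Khrapchenko and Spira, a Boolean function with a De Morgan formula of size $L$ also has one of depth $O(\log L)$. The constant in this theorem has been known since 1978 to lie between $1$ and $1.73$, but the trivial value $1$ has been excluded only when negations are forbidden.

\medskip
We show that the constant is strictly greater than $1$: there are read-once functions of $n$ variables whose De Morgan depth is at least $(1+c)\log_2 n-2$, for an absolute constant $c>0$. This follows from a rigidity theorem for NAND trees in which each gate divides its variables in a bounded ratio. Any formula of size $n^{1+o(1)}$ for such a tree, even one with negations and unbounded fan-in, has depth at least $1-o(1)$ times the average depth of the tree. In particular, saving any constant fraction of the depth of the complete binary AND-OR tree costs a polynomial factor in size.
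\end{abstract}

\section{Introduction}

One of the oldest questions in Boolean function complexity is how closely the depth of a function is tied to its formula size. A \emph{De Morgan formula} is a binary tree with AND and OR gates at its internal nodes and literals at its leaves. We write $L(f)$ for the least number of leaves of such a formula for $f$, and $D(f)$ for the least depth. The latter is also the least depth of a circuit for $f$ with binary AND and OR gates and free negations. Clearly $D(f)\ge\log L(f)$.\footnote{All logarithms are to base $2$.} Khrapchenko and Spira independently proved a converse (see \cite{Spi71} and \cite[Chapter~6]{Juk12}), whose sharpest published form is due to Khrapchenko \cite{Khr78}:

\medskip
\noindent{\bf Balancing Theorem.} {\it Every Boolean function $f$ satisfies $D(f)\le 1.73\log L(f)+O(1)$.}
\medskip

The best constant in this theorem,
\[ \beta=\limsup_{L\to\infty}\ \frac{\max\{D(f): L(f)\le L\}}{\log L}, \]
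is called the \emph{uniformity constant} of the De Morgan basis. If $\beta$ were $1$, then every formula, however lopsided, could be rewritten to be essentially as shallow as a complete binary tree of the same size.

The value of $\beta$ also matters for lower bounds. The best depth bound for an explicit function, $(3-o(1))\log n$, is obtained by taking the logarithm of a size bound \cite{Has98}. If $\beta=1$, nothing beyond lower-order terms could ever be gained by arguing about depth directly. In the language of Karchmer and Wigderson \cite{KW90}, the question is whether the communication complexity of their game is always asymptotic to the logarithm of the least number of leaves of a protocol for it.

\subsection{Our results}

We answer the following question in the negative.

\begin{question}\label{q:main}
Is it true that $D(f)\le(1+o(1))\log L(f)$ as $L(f)\to\infty$? Equivalently, is $\beta=1$?
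\end{question}

The natural candidates for a counterexample are unbalanced formulas whose gates alternate. A \emph{NAND tree} $T$ is a rooted tree whose leaves are distinct variables and whose internal nodes compute the NAND of their two children. Pushing negations to the leaves turns it into a read-once De Morgan formula, so the function $f_T$ it computes has $L(f_T)=n$, the number of leaves. Let $|v|$ be the number of leaves below a node $v$. We call $T$ \emph{$p$-balanced} if $|u|\ge p|v|$ whenever $u$ is a child of $v$, and we write $\Delta(T)$ for the average depth of its leaves.

One would like to say that a formula for $f_T$ that is not much larger than $T$ has to follow $T$ level by level. In the Karchmer--Wigderson game for $f_T$, the players must find a path down $T$ whose steps are known alternately to one and to the other, and it seems that they must take turns. With negations allowed, however, the hard pairs of inputs agree almost everywhere, and the players can exploit this. If their inputs differ only in coordinate $i$, then by sending the parity of her bits on a set $S$, Alice tells Bob whether $i\in S$, although she may not know this herself. They can also use their common bits as a one-time pad. The steps of the path can therefore be discovered, and made public, out of order. Our main result is that such devices cannot save a constant fraction of the depth without a polynomial increase in size. We prove it in Section~\ref{sec:rigidity}, first for gates of bounded fan-in.

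\begin{theorem}\label{thm:bounded}
For all $p\in(0,1/2]$, $\delta\in(0,1)$ and $B\ge2$ there is a constant $C$ such that the following holds. Let $T$ be a $p$-balanced NAND tree with $n$ leaves. If $f_T$ is computed by a formula of size $L$, depth $d$ and fan-in at most $B$, then
\[ d\ \ge\ (1-\delta)\,\Delta(T)-C\log(L/n). \]
\end{theorem}

The coefficient of $\Delta(T)$ does not depend on $B$, and this lets us remove the restriction on the fan-in.

\begin{theorem}\label{thm:unbounded}
The conclusion of Theorem~\ref{thm:bounded} holds for formulas with AND and OR gates of unbounded fan-in, with a constant $C$ depending only on $p$ and $\delta$.
\end{theorem}

For the complete binary tree, Theorem~\ref{thm:unbounded} says that formulas of depth $(1-\varepsilon)\log n$ need size $n^{1+c(\varepsilon)}$ for some $c(\varepsilon)>0$. This has the right form, since size $O(n^{1+\varepsilon/2})$ suffices for small $\varepsilon$ (Corollary~\ref{cor:complete}).

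\bigskip
\noindent{\bf Lower bound on the uniformity constant.}
A formula of fan-in $2$ and depth close to $\log n$ is automatically of size close to $n$. It therefore suffices to apply Theorem~\ref{thm:bounded} to a tree whose average depth exceeds $\log n$ by a constant factor. We do so in Section~\ref{sec:constant}.

\begin{theorem}\label{thm:constant}
There are an absolute constant $c>0$ and explicit read-once functions $f_n$ of $n$ variables such that $D(f_n)\ge(1+c)\log n-2$. Consequently $\beta>1$.
\end{theorem}

The constant $c$ given by our proof is very small, and we have not tried to optimize it. We do not determine $\beta$, and our proof does not apply to bases containing the XOR gate.

\medskip
\noindent{\bf Previous work.}
Upper bounds on $\beta$ were improved several times in the 1970s, to $1.81$ by Preparata and Muller \cite{PM76} and then to $1.73$ \cite{Khr78}. Bshouty, Cleve and Eberly \cite{BCE95} and Bonet and Buss \cite{BB94} showed that depth $O_\varepsilon(\log L)$ can be achieved with size $L^{1+\varepsilon}$.

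Lower bounds have come mostly from monotone models. Commentz-Walter \cite{Com79} proved an additive gap of order $\log\log n$ between monotone depth and the logarithm of size. Sergeev \cite{Ser19} obtained a multiplicative gap, showing that the uniformity constant of the monotone basis exceeds $1.06$. For monotone arithmetic formulas Coppersmith and Schieber \cite{CS99} proved a lower bound of $1.5$. For the De Morgan basis, the trade-off of Commentz-Walter and Sattler \cite{CS80} gives an additive gap that is unbounded but $o(\log n)$. To our knowledge no bound better than $\beta\ge1$ has been published.

Depth hierarchies for unbounded fan-in \cite{KPPY84,Has86} give much larger blow-ups in size than Theorem~\ref{thm:unbounded}, but for depths $o(\log n)$. Rossman's bound for parity \cite{Ros18} reaches depths up to a small multiple of $\log n$. What we need for Question~\ref{q:main} is a bound that remains nontrivial all the way up to the depth of the given tree.

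Our proof uses several known ideas. The hard distribution consists of the reluctant inputs of Saks and Wigderson \cite{SW86}, weighted by subtree size in the spirit of Barnum and Saks \cite{BS04}. Our accounting is the information-theoretic form of Khrapchenko's bound \cite{Khr71} (see \cite{KW90,GMWW17}). Revealing pointers alongside the messages of a protocol is a device from the pointer chasing lower bound of Nisan and Wigderson \cite{NW93}, where the players' inputs are independent. The main work here is to choose the moments at which pointers are revealed, and to control steps of the path that are learned out of order.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Notation.}
A \emph{formula} has AND and OR gates and literals at its leaves. Its size is its number of leaves, and its depth is the largest number of gates on a path from the root to a leaf. We write $\Ent$, $\MI$, $\KL$ and $\dTV$ for entropy, mutual information, relative entropy and total variation distance. The standard facts we use about them are listed in Appendix~\ref{ap:info}. Until Section~\ref{sec:constant} we fix a $p$-balanced NAND tree $T$ with $n\ge2$ leaves, the case $n=1$ being trivial, and we write $\Delta=\Delta(T)$. The sibling of a node $u$ is $\bar u$.

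\medskip
\noindent{\bf The hard distribution.}
For each node $v$ of $T$ and each bit $b$ we define a distribution $\mu_v^b$ on assignments to the variables below $v$, under which $v$ evaluates to $b$. If $v$ is a leaf, it is set to $b$. Otherwise:
\begin{itemize}
\item To sample $\mu_v^0$, sample $\mu_u^1$ independently for both children $u$ of $v$.
\item To sample $\mu_v^1$, pick a child $u$ with probability $|u|/|v|$, and sample $\mu_u^0$ and $\mu_{\bar u}^1$ independently.
\end{itemize}

Let $\bi$ be a uniformly random leaf, and let $\bv_0,\bv_1,\dots,\bv_{\bN}=\bi$ be \emph{the path} from the root to $\bi$. Thus $\E[\bN]=\Delta$. Given $\bi$, draw for each $t<\bN$ an independent sample $\bz_t$ from $\mu^1_{\bar u}$, where $u=\bv_{t+1}$. This assigns every variable except $\bi$. Since all siblings of the path evaluate to $1$, flipping variable $\bi$ flips every node on the path. Let $\bx$ be the completion with $f_T(\bx)=1$ and $\by$ the completion with $f_T(\by)=0$. Alice receives $\bx$ and Bob receives $\by$.

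The \emph{owner} of $\bv_t$ is the player on whose input it evaluates to $1$: Alice if $t$ is even, and Bob if $t$ is odd. The other player is its \emph{observer}. The following lemma is proved by a routine induction in Appendix~\ref{ap:omitted}.

\begin{lemma}\label{lem:dist}
Condition on the event that the path visits an internal node $v$.
\begin{enumerate}
\item The next node of the path is the unique child of $v$ that evaluates to $0$ on the owner's input.
\item The observer's input is independent of the next node, and its restriction to each child $u$ of $v$ has distribution $\mu_u^1$.
\end{enumerate}
Consequently $\Ent(\bi\mid\bx)+\Ent(\bi\mid\by)=\log n$.
\end{lemma}

Now fix a formula for $f_T$ of size $L$ and depth $d$. As in \cite{KW90}, the players walk down the formula, always staying at a subformula that is true on $\bx$ and false on $\by$. At an OR gate Alice sends the index of the first child that is true on $\bx$. At an AND gate Bob sends the index of the first child that is false on $\by$. Let $\bPi$ be the resulting sequence of at most $d$ \emph{messages}, and define the \emph{waste} of the formula to be
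\[ W=\Ent(\bPi\mid\bi). \]

\begin{proposition}[Small formulas waste little]\label{prop:waste}
The transcript $\bPi$ determines $\bi$, and $W=\Ent(\bPi)-\log n\le\log(L/n)$.
\end{proposition}

\begin{proof}
The walk ends at a literal that separates $\bx$ from $\by$, so its variable is $\bi$. Hence $\Ent(\bPi)=\Ent(\bi)+W=\log n+W$. Distinct transcripts lead to distinct leaves of the formula, so $\Ent(\bPi)\le\log L$.
\end{proof}

\section{Announcing the path}\label{sec:announce}

We will compare the number of messages with the length of the path by inserting additional steps into the protocol. In an \emph{announcement}, the owner of the current node of the path names the next node. Since $\bPi$ determines the path, announcements add nothing to the total entropy of the conversation, and so we are free to schedule them as we like.

A \emph{history} $h$ is a sequence of messages and announcements that occurs with positive probability. Its \emph{current node} is the node announced last, or the root if there has been no announcement. We write $\Pr_h$ for probability conditioned on $h$, and
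\[ \nu_h(w)=\Pr\nolimits_h[\text{the path visits }w]. \]
The schedule depends on two parameters $\eta,\tau\in(0,p/4]$, to be chosen in Section~\ref{sec:rigidity}.

\begin{definition}\label{def:good}
Let $h$ be a history whose current node $v$ is internal, and let $q(h)$ be the minimum of $\nu_h(u)$ over the two children $u$ of $v$. We say that $h$ is \emph{calm} if the following holds for all children $u,u'$ of $v$, not necessarily distinct, with $\nu_h(u)>0$. Conditioned on $h$ and on the path visiting $u$, the restriction to $u'$ of the input of the observer of $v$ is within total variation distance $\tau$ of $\mu^1_{u'}$. We say that $h$ is \emph{good} if it is calm and $q(h)\ge\eta$.
\end{definition}

The schedule is as follows. If the current node is internal and the history is not good, the next step is an announcement. Otherwise the next step is the next message of the protocol, and the process stops if there is none. This defines the histories by induction on their length.

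Once all messages have been sent the path is determined, so $q(h)=0$ at every remaining internal node. Hence the process makes exactly $\bN$ announcements. The empty history is good by Lemma~\ref{lem:dist}, so the first step is a message.

Each step has a speaker and a listener, and the symbol spoken is a function of the history and the speaker's input. Let $\lambda(h)$ be the mutual information, under $\Pr_h$, between the next symbol and the listener's input. If the next step is an announcement at $v$, we also put
\[ \kappa(h)=\sum_{u}\nu_h(u)\,\KL\big(Q_{h,u}\,\big\|\,\mu^1_{\bar u}\big). \]
Here the sum is over the children $u$ of $v$, and $Q_{h,u}$ is the distribution of the players' common input below $\bar u$, given $h$ and given that the path visits $u$. Our first lemma shows that the waste pays for both quantities.

\begin{lemma}\label{lem:account}
The expected sum of $\lambda$ over all steps equals $W$. The expected sum of $\kappa$ over all announcements is at most $W$.
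\end{lemma}

\begin{proof}
Let $\bh$ be the final history. The schedule is deterministic and $\bPi$ determines the path, so $\bh$ and $\bPi$ determine each other. Given either player's input, $\bi$ determines the other input, and so $\bh$ and $\bi$ determine each other. By Proposition~\ref{prop:waste} and Lemma~\ref{lem:dist},
\[ W=\Ent(\bh)-\Ent(\bh\mid\bx)-\Ent(\bh\mid\by). \]
Expand all three terms by the chain rule. At each step the symbol has entropy zero given the history and the speaker's input. What remains is its entropy given the history, minus its entropy given the history and the listener's input. This is the expectation of $\lambda$ at that step, which proves the first claim.

For the second, let $\bz_t$ be empty when $t\ge\bN$. When $t<\bN$, let $\bh_t$ be the history just after $\bv_{t+1}$ is announced, and let $\boldsymbol{\mu}_t=\mu^1_{\bar u}$ for $u=\bv_{t+1}$. This announcement contributes
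\[ \E\Big[\mathbf 1_{t<\bN}\,\KL\big(\mathrm{law}(\bz_t\mid\bh_t)\,\big\|\,\boldsymbol{\mu}_t\big)\Big]
\ \le\ \E\Big[\mathbf 1_{t<\bN}\,\KL\big(\mathrm{law}(\bz_t\mid\bPi)\,\big\|\,\boldsymbol{\mu}_t\big)\Big]
\ =\ \MI(\bz_t;\bPi\mid\bi) \]
to the expected sum of $\kappa$. The inequality is by convexity, since $\bh_t$ is a function of $\bPi$ and determines $\boldsymbol{\mu}_t$. The equality holds since $\bPi$ determines $\bi$, and $\boldsymbol{\mu}_t$ is the distribution of $\bz_t$ given $\bi$. Finally the $\bz_t$ are independent given $\bi$, so $\sum_t\MI(\bz_t;\bPi\mid\bi)\le\Ent(\bPi\mid\bi)=W$.
\end{proof}

We now identify two kinds of step that cannot occur often unless the waste is large. Call an announcement \emph{costly} if it is made at a history $h$ that is not calm and has $q(h)\ge\eta/2$. The reason for the name is the following. Suppose something is publicly known about the observer's input below a child $u$, in the event that the path enters $u$. Either the same thing is known when the path avoids $u$, and then it is information about an irrelevant subtree, or else the observer can use it to predict the announcement.

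\begin{proposition}\label{prop:costly}
The expected number $A$ of costly announcements is at most $16W/(\eta\tau^2)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:account} it suffices to show that $\lambda(h)+\kappa(h)\ge\eta\tau^2/8$ whenever a costly announcement is made at $h$. Let $u,\bar u$ be the children of the current node. Let $P$ be the distribution of the observer's input given $h$, and let $P_u,P_{\bar u}$ be its distributions given also the next node. By Pinsker's inequality and the triangle inequality,
\[ \lambda(h)=\nu_h(u)\KL(P_u\|P)+\nu_h(\bar u)\KL(P_{\bar u}\|P)
\ge\eta\big(\dTV(P_u,P)^2+\dTV(P_{\bar u},P)^2\big)\ge\frac\eta2\,\dTV(P_u,P_{\bar u})^2. \]
Pinsker's inequality also gives
\[ \kappa(h)\ge\eta\big(\dTV(Q_{h,u},\mu^1_{\bar u})^2+\dTV(Q_{h,\bar u},\mu^1_{u})^2\big). \]
Suppose $\lambda(h)+\kappa(h)<\eta\tau^2/8$. Then the three distances on the right-hand sides are all less than $\tau/2$. The marginal of $P_{\bar u}$ below $u$ is $Q_{h,\bar u}$, which is within $\tau/2$ of $\mu_u^1$, and so the marginal of $P_u$ below $u$ is within $\tau$ of $\mu^1_u$. The same holds with $u$ and $\bar u$ exchanged. Thus $h$ is calm, a contradiction.
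\end{proof}

An announcement of the node $u$ at history $h$ is \emph{predicted} if $\nu_h(u)>1-\eta$. A message is a \emph{jump} if the two steps immediately after it are both predicted announcements. A jump settles two consecutive steps of the path. One of them belongs to the listener, and so the message must tell the public something about the listener's input.

\begin{proposition}\label{prop:jumps}
The expected number of jumps is at most $A+2W/\eta^2$.
\end{proposition}

\begin{proof}
Consider a jump leading from history $h$ to history $h'$. The current node $v$ is internal, so $h$ is good. By the definition of a jump, there are a child $u$ of $v$ and a child $w$ of $u$ with
\[ \nu_{h'}(u)>1-\eta\qquad\text{and}\qquad\nu_{h'}(w)>(1-\eta)\,\nu_{h'}(u). \]
Let $E$ be the event that $w$ evaluates to $0$ on the input of the observer of $v$. That player owns $u$ if the path visits $u$, so $E$ occurs whenever the path visits $w$. On the other hand $\mu_u^1(E)=|w|/|u|\le1-p$. There are three cases.
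\begin{enumerate}
\item \emph{The listener is the observer of $v$.} Since $h$ is calm, $\Pr_h[E]\le1-p+\tau$, whereas $\Pr_{h'}[E]>1-2\eta$. These differ by at least $p/4\ge\eta$.
\item \emph{The listener is the owner of $v$, and $q(h')<\eta/2$.} The event that the path visits $\bar u$ is determined by the listener's input. Its probability falls from at least $\eta$ to less than $\eta/2$.
\item \emph{The listener is the owner of $v$, and $q(h')\ge\eta/2$.} Given $h'$ and given that the path visits $u$, the probability of $E$ exceeds $1-\eta>\mu^1_u(E)+\tau$. So $h'$ is not calm, and the next step is a costly announcement.
\end{enumerate}
The expected number of jumps of the third kind is at most $A$. In the first two cases, the message moves the conditional distribution of the listener's input by at least $\eta/2$ in total variation. By Pinsker's inequality, the probability given $h$ of such a message is at most $2\lambda(h)/\eta^2$. Lemma~\ref{lem:account} completes the proof.
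\end{proof}

\section{Depth rigidity for NAND trees}\label{sec:rigidity}

Proposition~\ref{prop:jumps} shows that few messages are followed by two or more predicted announcements, but it does not limit how many may follow. The players might use spare room in their messages to work on a distant part of the path, and release a long run of predicted announcements when the current node gets there. To rule this out we introduce a potential that detects such a run as it approaches.

Let $\alpha=\frac14\log\frac1{1-p}$. Given a history $h$ and a path consistent with it, let $w_0,w_1,\dots$ be the nodes of the path from the current node onward, and define the \emph{lead}
\[ m=\max_{r\ge0}\ \big(\alpha r+\log\nu_h(w_r)\big). \]
Taking $r=0$ shows that $m\ge0$. At the empty history $\nu_h(w_r)\le(1-p)^r=2^{-4\alpha r}$, so $m=0$.

The \emph{surprise} of a step is $s=\log(1/\rho)$, where $\rho$ is the probability, given the preceding history, of the symbol that is spoken. A step multiplies each $\nu_h(w)$ by at most $2^s$, and an announcement also reduces each distance $r$ by $1$. Hence the lead $m'$ after the step satisfies
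\begin{equation}\label{eq:lead}
m'\le m+s\quad\text{for a message},\qquad m'\le m+s-\alpha\quad\text{for an announcement}.
\end{equation}
The next lemma says that a large lead would be visible in the observer's input.

\begin{lemma}\label{lem:tail}
Let $C_0=2^{2\alpha}/(2^\alpha-1)$. If $h$ is calm and $a>0$, then $\Pr_h[m\ge a]\le\tau+C_02^{-a}$.
\end{lemma}

\begin{proof}
Let $v$ be the current node. Call a node $w$ at distance $r$ below $v$ \emph{heavy} if $\nu_h(w)\ge2^{a-\alpha r}$. There are at most $2^{\alpha r-a}$ heavy nodes at distance $r$, and none at distance $0$. We have $m\ge a$ exactly when the path visits a heavy node.

Fix a child $u$ of $v$ with $\nu_h(u)>0$. For a node $w$ in the subtree of $u$, at distance $r$ from $v$, let $E_w$ be the set of assignments below $u$ on which the $r$ nodes from $u$ down to $w$ evaluate to $1,0,1,0,\dots$. If the path visits $w$, then the input of the observer of $v$ lies in $E_w$. For a sample from $\mu^1_u$ to lie in $E_w$, the sampling procedure must pick a prescribed child $\lfloor r/2\rfloor$ times, and so
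\[ \mu^1_u(E_w)\le(1-p)^{\lfloor r/2\rfloor}\le2^{-2\alpha(r-1)}. \]
The union of the sets $E_w$ over heavy nodes $w$ therefore has $\mu_u^1$-measure at most
\[ \sum_{r\ge1}2^{\alpha r-a}\cdot2^{-2\alpha(r-1)}=C_02^{-a}. \]
Since $h$ is calm, the probability of visiting a heavy node, given $h$ and given that the path visits $u$, is at most $\tau+C_02^{-a}$. Averaging over $u$ proves the lemma.
\end{proof}

We can now prove the main result.

\begin{restate}{Theorem~\ref{thm:bounded}}
If $T$ is a $p$-balanced NAND tree with $n$ leaves, and $f_T$ has a formula of size $L$, depth $d$ and fan-in at most $B$, then $d\ge(1-\delta)\Delta(T)-C\log(L/n)$, where $C=C(p,\delta,B)$.
\end{restate}

\begin{proof}
We choose the parameters in the following order. First take $a>0$ large enough and $\tau\in(0,p/4]$ small enough that
\begin{equation}\label{eq:choose-a}
\sqrt{2B\big(\tau+(C_0+B)2^{-a}\big)}\le\frac{\alpha\delta}4.
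\end{equation}
Next let $R=\lceil4a/\alpha\rceil+1$. Finally take $\eta\in(0,p/4]$ small enough that
\begin{equation}\label{eq:choose-eta}
\log\frac1{1-\eta}\le\frac\alpha2\qquad\text{and}\qquad(R+2)\eta+\frac2\alpha\,\eta\log\frac1\eta\le\frac\delta2.
\end{equation}
All of these depend only on $p$, $\delta$ and $B$.

Run the process of Section~\ref{sec:announce}. Call an announcement \emph{deep} if it is the first of $R$ consecutive steps that are all predicted announcements. Let $\boldsymbol U$, $\boldsymbol J$ and $\boldsymbol K$ be the numbers of unpredicted announcements, jumps and deep announcements, respectively.

We first bound the length of the path in terms of these counts. A \emph{run} is a maximal block of consecutive steps that are predicted announcements. The first step is a message, so every run comes immediately after a message or an unpredicted announcement. Hence there are at most $d+\boldsymbol U$ runs, and at most $\boldsymbol J+\boldsymbol U$ of them have length greater than $1$. In each run, all but the last $R-1$ announcements are deep. Since there are $\bN$ announcements in all,
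\begin{equation}\label{eq:count}
\bN\le\boldsymbol U+(d+\boldsymbol U)+R(\boldsymbol J+\boldsymbol U)+\boldsymbol K.
\end{equation}

Next we consider the unpredicted announcements. If an announcement is made at a history with $q(h)\ge\eta$, then $h$ is not calm, because it is not good. Such an announcement is costly, and its expected surprise is at most $1$. If instead $q(h)<\eta$, the announcement is unpredicted only when it names the less likely child. This has probability $q(h)$ and surprise $\log(1/q(h))$. The expected number of announcements is $\Delta$, and $x\log(1/x)$ is increasing on $[0,\eta]$. Writing $\boldsymbol S$ for the total surprise of the unpredicted announcements, we conclude that
\begin{equation}\label{eq:unpredicted}
\E[\boldsymbol U]\le A+\eta\Delta\qquad\text{and}\qquad\E[\boldsymbol S]\le A+\eta\log(1/\eta)\,\Delta.
\end{equation}

To bound $\boldsymbol K$ we follow the potential $\Phi=\max\{m-2a,0\}$, which starts at $0$ and is never negative.
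\begin{itemize}
\item A predicted announcement has surprise at most $\alpha/2$ by \eqref{eq:choose-eta}, so by \eqref{eq:lead} it decreases $m$ by at least $\alpha/2$. In particular it does not increase $\Phi$.

\item At the history $h$ just before a deep announcement, $\nu_h(w_R)$ is the product of the conditional probabilities of the next $R$ announcements, and so it is at least $2^{-R\alpha/2}$. Thus $m\ge R\alpha/2\ge2a+\alpha/2$, and the announcement decreases $\Phi$ by at least $\alpha/2$.

\item An unpredicted announcement increases $\Phi$ by at most its surprise.

\item A message sent when the current node is a leaf leaves $m$ equal to $0$. Any other message is sent at a good history $h$. By \eqref{eq:lead} it increases $\Phi$ by at most its surprise $s$, and does not increase $\Phi$ at all unless $m\ge a$ or $s\ge a$. The message has at most $B$ possible values, so $\Pr_h[s\ge a]\le B2^{-a}$. Also $\E_h[s^2]\le2B$, because $x\log^2(1/x)\le2$ on $[0,1]$. By Cauchy--Schwarz, Lemma~\ref{lem:tail} and \eqref{eq:choose-a}, the expected increase given $h$ is at most
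\[ \sqrt{\E_h[s^2]\cdot\Pr\nolimits_h[m\ge a\text{ or }s\ge a]}\le\frac{\alpha\delta}4. \]
\end{itemize}
There are at most $d$ messages, and the total decrease of $\Phi$ cannot exceed its total increase. Therefore
\begin{equation}\label{eq:deep}
\E[\boldsymbol K]\le\frac2\alpha\,\E[\boldsymbol S]+\frac\delta2\,d.
\end{equation}

Now take expectations in \eqref{eq:count}, and substitute \eqref{eq:unpredicted}, \eqref{eq:deep} and Proposition~\ref{prop:jumps}:
\[ \Delta\le\Big(1+\frac\delta2\Big)d+\Big((R+2)\eta+\frac2\alpha\,\eta\log\frac1\eta\Big)\Delta+\Big(2R+2+\frac2\alpha\Big)A+\frac{2R}{\eta^2}\,W. \]
By \eqref{eq:choose-eta} and Proposition~\ref{prop:costly}, this gives $(1-\delta/2)\Delta\le(1+\delta/2)d+CW$ with
\[ C=\frac{16\,(2R+2+2/\alpha)}{\eta\tau^2}+\frac{2R}{\eta^2}. \]
Hence $d\ge(1-\delta)\Delta-CW$, and $W\le\log(L/n)$ by Proposition~\ref{prop:waste}.
\end{proof}

\subsection{Formulas of unbounded fan-in}

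Wide gates can be replaced by trees of narrow ones at a small total cost in depth, provided that large subformulas are kept near the top. This is a standard use of Kraft's inequality, and we give the proof in Appendix~\ref{ap:omitted}.

\begin{lemma}\label{lem:fanin}
For every integer $B\ge2$, a formula of size $L$ and depth $d$ is equivalent to one of size $L$, fan-in at most $B$ and depth at most $d+\log L/\log B$.
\end{lemma}

\begin{restate}{Theorem~\ref{thm:unbounded}}
If $T$ is a $p$-balanced NAND tree with $n$ leaves, and $f_T$ has a formula of size $L$ and depth $d$, then $d\ge(1-\delta)\Delta(T)-C\log(L/n)$, where $C=C(p,\delta)$.
\end{restate}

\begin{proof}
Each step of the path has entropy at most $1$, so $\log n\le\Delta$ and $\log L\le\Delta+\log(L/n)$. Apply Lemma~\ref{lem:fanin} with $B=\lceil2^{2/\delta}\rceil$, and then Theorem~\ref{thm:bounded} with $\delta/2$ in place of $\delta$. If $C'$ is the constant of that theorem, we get
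\[ d+\frac\delta2\big(\Delta+\log(L/n)\big)\ge\Big(1-\frac\delta2\Big)\Delta-C'\log(L/n). \]
Since $L\ge n$, the claim holds with $C=C'+1$.
\end{proof}

\begin{corollary}\label{cor:complete}
Fix $\varepsilon\in(0,1/3]$, and let $T$ be the complete binary NAND tree with $n$ leaves. For all large $n$, the least size of a formula of depth at most $(1-\varepsilon)\log n$ for $f_T$ lies between $n^{1+c(\varepsilon)}$ and $2n^{1+\varepsilon/2}$, where $c(\varepsilon)>0$.
\end{corollary}

\begin{proof}
Here $\Delta=\log n$, so Theorem~\ref{thm:unbounded} with $p=1/2$ and $\delta=\varepsilon/2$ gives $\log(L/n)\ge\frac{\varepsilon}{2C}\log n$.

For the upper bound, write $T$ with alternating layers of AND and OR gates. In a block of four consecutive layers, exchange the middle two by the distributive law, and merge them with the outer two. This doubles the size and saves two layers. For large $n$ we can do so in $\lceil(\varepsilon/2)\log n\rceil$ disjoint blocks.
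\end{proof}

\section{Lower bound on the uniformity constant}\label{sec:constant}

It remains to exhibit a balanced tree that is deeper on average than its size requires. Let $T_1$ be a single leaf. For $n\ge2$, let $T_n$ be the NAND of copies of $T_{\lceil n/4\rceil}$ and $T_{n-\lceil n/4\rceil}$ on disjoint sets of variables.

\begin{lemma}\label{lem:tree}
The tree $T_n$ is $\frac14$-balanced, and $\Delta(T_n)\ge1.029\log n-2$.
\end{lemma}

\begin{proof}
The smaller child of a node with $k\ge2$ leaves receives a fraction $\lceil k/4\rceil/k\ge1/4$ of them. For $k\ge3$ this fraction is at most $2/5$: this is immediate for $k=3,4$, and $(k+3)/(4k)\le2/5$ for $k\ge5$. At such a node, the next step of the path to a uniform leaf has entropy at most that of a coin of bias $2/5$, which is less than $0.971$. A path visits at most one node with exactly two leaves. By the chain rule $\log n\le0.971\,\Delta(T_n)+1$, and the claim follows.
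\end{proof}

\begin{restate}{Theorem~\ref{thm:constant}}
There is an absolute constant $c>0$ such that the functions $f_n=f_{T_n}$ satisfy $L(f_n)=n$ and $D(f_n)\ge(1+c)\log n-2$.
\end{restate}

\begin{proof}
Let $C$ be the constant of Theorem~\ref{thm:bounded} for $p=1/4$, $\delta=0.01$ and $B=2$. A De Morgan formula of depth $d=D(f_n)$ has size at most $2^d$, so by Lemma~\ref{lem:tree},
\[ d\ge0.99\,(1.029\log n-2)-C(d-\log n). \]
Thus $(1+C)d\ge(1.018+C)\log n-2$, which proves the theorem with $c=0.018/(1+C)$.
\end{proof}

\appendix

\section{Information Theory}\label{ap:info}

All random variables in this paper take finitely many values. Besides the chain rule, we use the following facts (see \cite{CT06}).
\begin{itemize}
\item \emph{Mutual information as a divergence.} $\MI(X;Y)=\sum_y\Pr[Y=y]\,\KL\big(\mathrm{law}(X\mid Y=y)\,\|\,\mathrm{law}(X)\big)$.
\item \emph{Convexity.} $\KL(P\|Q)$ is a convex function of $P$.
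\item \emph{Pinsker's inequality.} $\KL(P\|Q)\ge2\,\dTV(P,Q)^2$, where $\dTV(P,Q)=\max_E|P(E)-Q(E)|$.
\item \emph{Superadditivity.} If $Z_1,\dots,Z_k$ are independent, then $\sum_t\MI(Z_t;Y)\le\MI(Z_1,\dots,Z_k;Y)\le\Ent(Y)$.
\item \emph{Kraft's inequality.} If positive integers $\ell_j$ satisfy $\sum_jB^{-\ell_j}\le1$, then they are the depths of the leaves of a rooted tree in which every node has at most $B$ children.
\end{itemize}

\section{Omitted Proofs}\label{ap:omitted}

\begin{restate}{Lemma~\ref{lem:dist}}
Given that the path visits an internal node $v$, the next node is the unique child that evaluates to $0$ on the owner's input. The observer's input is independent of the next node, and has distribution $\mu^1_u$ below each child $u$. Consequently $\Ent(\bi\mid\bx)+\Ent(\bi\mid\by)=\log n$.
\end{restate}

\begin{proof}
The first claim holds because values alternate along the path and all siblings of the path evaluate to $1$.

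For the second, we show by induction on $|v|$ that, given that the path visits $v$, the inputs of the owner and the observer below $v$ have distributions $\mu^1_v$ and $\mu_v^0$. This is clear for a leaf. For an internal node $v$, condition further on the next node being $u$, which has probability $|u|/|v|$. The players exchange roles at $u$. So below $u$ the owner of $v$ has distribution $\mu_u^0$, and the observer of $v$ has distribution $\mu^1_u$. Below $\bar u$ both see an independent sample from $\mu^1_{\bar u}$. Averaging over $u$ gives $\mu^1_v$ for the owner, while the observer has $\mu_v^0$ for each choice of $u$.

Given that the path visits $v$, the variables outside the subtree of $v$ are independent of those inside it and of the rest of the path. Hence the observer's entire input is independent of the next node.

Finally, put $\bv_t=\bi$ for $t>\bN$. Ownership is determined by the parity of $t$, so the two claims give
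\[ \Ent(\bv_{t+1}\mid\bv_t,\bx)+\Ent(\bv_{t+1}\mid\bv_t,\by)=\Ent(\bv_{t+1}\mid\bv_t) \]
for every $t$. Since $\bv_t$ determines the earlier nodes of the path, summing over $t$ gives $\Ent(\bi\mid\bx)+\Ent(\bi\mid\by)=\Ent(\bi)=\log n$.
\end{proof}

\begin{restate}{Lemma~\ref{lem:fanin}}
For every integer $B\ge2$, a formula of size $L$ and depth $d$ is equivalent to one of size $L$, fan-in at most $B$ and depth at most $d+\log L/\log B$.
\end{restate}

\begin{proof}
We may assume that every gate has at least two children. Consider a gate whose children have sizes $L_1,\dots,L_k$, with sum $L_0$. The integers $\ell_j=\lceil\log(L_0/L_j)/\log B\rceil$ satisfy Kraft's inequality. We may therefore replace the gate by a tree of gates of the same type and fan-in at most $B$, with the $j$th child at depth at most $\ell_j\le1+\log(L_0/L_j)/\log B$. Doing this at every gate preserves the size. Along any path from the root to a leaf the logarithms telescope to $\log L$, which gives the bound on the depth.
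\end{proof}

\end{document}
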